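\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Sm}{\mathcal S}
\newcommand{\TO}{\mathrm{Top}/O}

\begin{document}
\title[Exotic smoothings in rank one]{Negatively curved exotic smoothings of complex and quaternionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex, quaternionic or octonionic hyperbolic space of real dimension at least six, and let $\varepsilon>0$. We show that some closed manifold locally isometric to $X$ is homeomorphic, but not diffeomorphic, to a manifold with sectional curvatures in $[-4-\varepsilon,-1]$. This was known only in special dimensions. The complex case rests on the virtual triviality of flat bundles with complex holonomy. We deduce from it that a closed arithmetic ball quotient of the first type has a finite cover with trivial Spivak fibration. As a corollary, the connected sums of a suitable cover with homotopy spheres are all negatively curved, and they determine the homotopy sphere up to orientation.
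\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be one of the symmetric spaces $\mathbb{CH}^m$, $\mathbb{HH}^m$ (with $m\ge 2$) or $\mathbb{OH}^2$, scaled so that its sectional curvatures fill the interval $[-4,-1]$, and let $n$ be its real dimension. An {\sl $X$-manifold} is a quotient $M=\Gamma\backslash X$ by a torsion-free cocompact lattice. An {\sl exotic smoothing} of $M$ is a smooth manifold which is homeomorphic but not diffeomorphic to $M$. We call a Riemannian metric {\sl $\varepsilon$-pinched} if its sectional curvatures lie in $[-4-\varepsilon,-1]$. The group of homotopy $k$-spheres is denoted by $\Theta_k$.

\emph{For which $X$ does some $X$-manifold have an exotic smoothing of negative curvature?}

For real hyperbolic space such smoothings exist in all dimensions $n\geq 6$, by work of Farrell, Jones and Ontaneda \cite{FJ89,On,FJO}. Farrell and Jones \cite{FJ94} found $\varepsilon$-pinched examples for $\mathbb{CH}^m$ when $m=4$ or $m\equiv 1 \pmod 4$. Aravinda and Farrell treated $\mathbb{OH}^2$ and $\mathbb{HH}^m$ for $m=2,4,5$ \cite{AF1,AF2}. Further dimensions were added later; see \cite{Ka,BK} and, most recently, the work of Basu and Biswas \cite{BB}, which covers for instance $\mathbb{CH}^{36t+10}$ and $\mathbb{CH}^{36t+20}$.

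These complex, quaternionic and octonionic examples are connected sums $M\#\Sigma$ with $\Sigma\in\Theta_n$. They are told apart from $M$ by a tangential map to the compact dual of $X$ \cite{FJ94,Ok}. This requires $\Theta_n\neq0$, which fails for $n=6,12,56$. It also requires that $\Sigma$ change the smooth structure of a projective space, and that has to be decided by computations in stable homotopy theory.

An $\mathbb{CH}^m$-manifold is of the {\sl first type} if $\Gamma$ is commensurable with the group of integral points of a Hermitian form over a CM field, of signature $(m,1)$ at one place and definite at the others. Such manifolds exist for every $m$.

\begin{theo}\label{main}
Assume that $n\ge 6$ and let $\varepsilon>0$. Then some $X$-manifold $M$ has an $\varepsilon$-pinched exotic smoothing. In each of the following cases $M$ can be chosen among the finite covers of a given $X$-manifold $M_0$.
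\begin{enumerate}
\item The dimension $n$ is divisible by $4$, and $M_0$ is arbitrary.
\item $X=\mathbb{CH}^m$ with $m\ge4$, and $M_0$ is of the first type.
\end{enumerate}
\end{theo}

Case (1) includes all quaternionic and octonionic hyperbolic manifolds. The theorem answers the question for every $X$ except $\mathbb{CH}^2$, about which we prove nothing. Together with \cite{FJ94} it applies to covers of an arbitrary $M_0$ unless $n\equiv6\pmod 8$; in those dimensions we only treat particular lattices. One cannot take $\varepsilon=0$ in the complex case \cite{He,YZ}.

Our starting point is the theorem of Chatterji, Mislin and Pittet \cite{CMP}, which extends that of Deligne and Sullivan \cite{DS}. It says that real characteristic classes are the only obstruction to trivializing all flat bundles with a given connected complex structure group on finite covers. Its proof removes the torsion obstructions by reducing the holonomy modulo a maximal ideal. The tangent bundle of a ball quotient has a non-zero real Pontrjagin class, so it stays stably non-trivial on every finite cover. But a stable spherical fibration has no real characteristic classes, and one may hope that the same principle applies to it. It does, once it is combined with a theorem of Stover and Toledo \cite{ST}.

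\begin{theo}\label{spivak}
Every $\mathbb{CH}^m$-manifold of the first type has a finite cover whose Spivak normal fibration is trivial.
\end{theo}

The proof of Theorem \ref{main} has a geometric and a topological part. We show that any change of smooth structure supported in a collar around a compact totally geodesic submanifold becomes $\varepsilon$-pinched in a finite cover. This extends to $X$ a method used in constant curvature in \cite{FJ89,On,FJO}. We then change the smooth structure along a closed geodesic by an element of $\Theta_{n-1}$, a group which is almost never zero. Theorem \ref{spivak} shows that no such change is lost, so the compact dual is not needed. (For stably parallelizable real hyperbolic manifolds, compare \cite{FJ89,BT}.) In case (1) one large prime can replace Theorem \ref{spivak}. In dimension six we use a real hyperbolic $3$-manifold instead of a geodesic.

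The same argument settles the problem of connected sums for lattices of the first type.

\begin{coro}\label{sums}
Let $M_0$ be a $\mathbb{CH}^m$-manifold of the first type, $m\ge4$, and let $\varepsilon>0$. There is a finite cover $M$ of $M_0$ such that $M\#\Sigma$ has an $\varepsilon$-pinched metric for every $\Sigma\in\Theta_{2m}$, and such that $M\#\Sigma$ and $M\#\Sigma'$ are diffeomorphic only if $\Sigma'=\pm\Sigma$.
\end{coro}

The corresponding statement for the compact dual is false: the inertia group of $\mathbb{CP}^m$ is non-trivial for many $m$ \cite{BK}.

Section 2 contains the proof of Theorem \ref{spivak}, and Section 3 the construction of the metrics. Section 4 provides the submanifold needed in dimension six. Theorem \ref{main} is proved in Section 5 and Corollary \ref{sums} in Section 6. Passing to a finite cover, we always assume that $\Gamma$ lies in the identity component of the isometry group, so that $M$ is orientable.

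\section{The Spivak fibration of a ball quotient}

We use two known results.

\begin{lemma}[{\cite{DS}, \cite[Lemma 2.2]{CMP}}]\label{flat}
A flat principal $SL(k,\C)$-bundle over a finite connected complex becomes trivial on some finite cover.
\end{lemma}

\begin{lemma}\label{first}
Let $\Gamma<PU(m,1)$ be a cocompact lattice of the first type.
\begin{enumerate}
\item The preimage of $\Gamma$ in any connected covering group of $PU(m,1)$ is residually finite \cite{ST}.
\item Some subgroup of finite index in $\Gamma$ maps onto $\Z$ \cite{Kaz}.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{spivak}]
Let $BF$ be the classifying space for stable spherical fibrations. Its homotopy groups are finite, so the group $[\mathbb{CP}^m,BF]$ is finite. Let $d$ be its order and put $N=d\cdot m!$.

Let $K\cong U(m)$ be the stabilizer in $SU(m,1)$ of a negative line, and let $\kappa:K\to U(1)$ be the character by which it acts on this line. Then $\kappa$ induces an isomorphism $\pi_1(SU(m,1))=\pi_1(K)\to\Z$. Let $G_N$ be the connected $N$-fold cover of $SU(m,1)$. On the preimage of $K$ in $G_N$, the character $\kappa$ has an $N$-th root.

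The centre of $G_N$ is finite. By Lemma \ref{first}, the preimage of $\Gamma$ in $G_N$ has a subgroup $\Gamma_1$ of finite index which meets the centre trivially. It projects isomorphically onto a subgroup of finite index in $\Gamma$. Over $M_1=\Gamma_1\backslash X$ we have the flat bundle $E$ with holonomy
$$\Gamma_1\to SU(m,1)\subset SL(m+1,\C),$$
and the tautological line bundle $L\subset E$, which is associated with $\kappa$. The root of $\kappa$ gives a line bundle $\Lambda$ with $\Lambda^{N}\cong L^{-1}$. Since $TM_1\cong\operatorname{Hom}(L,L^\perp)$,
$$TM_1\oplus\C\cong\operatorname{Hom}(L,E)\cong E\otimes\Lambda^N .$$
By Lemma \ref{flat}, $E$ is trivial on a finite cover $M$ of $M_1$. There $TM\oplus\C$ is a sum of $m+1$ copies of $\Lambda^N$.

As $M$ has dimension $2m$, the bundle $\Lambda$ is pulled back from the Hopf bundle $1+x\in K(\mathbb{CP}^m)=\Z[x]/(x^{m+1})$. For $1\le i\le m$ the integer $\binom Ni=\frac Ni\binom{N-1}{i-1}$ is a multiple of $d$. Hence $(1+x)^N-1$ is divisible by $d$ in reduced $K$-theory, and its image in $[\mathbb{CP}^m,BF]$ is zero. So the stable spherical fibration of $TM$ is trivial, and so is its inverse, the Spivak fibration.
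\end{proof}

\section{Metrics with a twisted collar}

Let $P\subset X$ be a proper totally geodesic subspace, possibly a point. Let $H$ be a torsion-free discrete group of isometries of $X$ which preserves $P$, with compact quotient $Y=H\backslash P$. Put $W=H\backslash X$ and let $S$ be the unit normal bundle of $Y$ in $W$. The exponential map identifies $W\setminus Y$ with $S\times(0,\infty)$, the second coordinate being the distance $r$ to $Y$. For a diffeomorphism $\varphi$ of $S$ and $b>0$, let $W_\varphi$ be obtained from $\{r\le b\}$ and $\{r\ge b\}$ by gluing $(v,b)$ to $(\varphi(v),b)$.

The next lemma is proved by passing slowly from the geometry of $X$ to almost constant curvature and back. Interpolations of this kind were made around a point in \cite{FJ94,AF1,AF2}, and around a complex hypersurface in \cite{Mi}. Our argument does not depend on the type of $Y$.

\begin{lemma}\label{metric}
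For every $\varphi$ and every $\varepsilon>0$ there are numbers $b<R$ and a metric on $W_\varphi$ which has sectional curvatures in $[-4-\varepsilon,-1+\varepsilon]$ and agrees with the metric of $W$ on $\{r\ge R\}$.
\end{lemma}

\begin{proof}
{\sl The metric at infinity}. For $v\in S$, the orthogonal complement of $v$ is the sum of the eigenspaces $E_1$ and $E_2$ of the Jacobi operator for the eigenvalues $-1$ and $-4$. These form smooth bundles over $S$. A tangent vector to $S$ at $v$ defines a Jacobi field $J$ along the normal geodesic, with $J(0)$ tangent and $J'(0)$ normal to $Y$. In a parallel frame,
$$J(r)=e^r\alpha+e^{-r}\alpha_-+e^{2r}\beta+e^{-2r}\beta_- ,$$
where $\alpha,\alpha_-$ are smooth $1$-forms on $S$ with values in $E_1$, and $\beta,\beta_-$ are smooth $1$-forms with values in $E_2$. The function $|J|^2$ is convex and has derivative zero at $r=0$, so it tends to zero only if $J=0$. Thus $(\alpha,\beta):TS\to E_1\oplus E_2$ is injective, hence an isomorphism. The metric of $W$ is
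\begin{equation}\label{asym}
dr^2+e^{2r}|\alpha|^2+e^{4r}|\beta|^2+q_r ,
\end{equation}
where the tensor $q_r$ on $S$ is bounded together with all its derivatives, including those in $r$.

{\sl A family of models}. For a positive function $f(r)$ put
$$g_f=dr^2+e^{2r}|\alpha|^2+f^2|\beta|^2,\qquad a=f'/f,\qquad t=fe^{-2r}.$$
We only consider functions with $e^r\le f\le e^{2r}$, $1\le a\le3$ and $|a'|\le1$. The error terms below are uniform in such $f$.

Local orthonormal frames of $E_1$ and $E_2$ give an orthonormal coframe $e^r\alpha^i$, $f\beta^\mu$ on each level set of $r$. Let $c^\mu_{ij}$ be the coefficient of $\alpha^i\wedge\alpha^j$ in $d\beta^\mu$; it is a function on $S$. The structure functions of the coframe are the $t\,c^\mu_{ij}$, together with products of a function on $S$ by $e^{-r}$, $1/f$ or $e^r/f^2$. These products are $O(e^{-r})$. So is the derivative of any structure function along a unit vector tangent to the level set. It follows that:
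\begin{itemize}
\item the connection coefficients of the level set are $t$ times a linear expression in the $c^\mu_{ij}$, up to $O(e^{-r})$;
\item its curvature tensor is $t^2$ times a quadratic expression in the $c^\mu_{ij}$, up to $O(e^{-r})$.
\end{itemize}
The shape operator of the level set is $D=1+(a-1)\Pi$, where $\Pi$ is the orthogonal projection onto $\ker\alpha$. The radial curvature operator is $-1$ on $\ker\beta$ and $-(a^2+a')$ on $\ker\alpha$.

Every tangent plane has an orthonormal basis $x\partial_r+y\xi,\ \eta$, where $x^2+y^2=1$ and $\xi,\eta$ are orthonormal and tangent to the level set. By the equations of Gauss and Codazzi, its curvature is $K(a,a',t;x,y)+O(e^{-r})$, where
\begin{align*}
K(a,a',t;x,y)={}&-x^2\bigl(1+(a^2+a'-1)|\Pi\eta|^2\bigr)-y^2G_a\\
&+2xy(a-1)t\,C+y^2t^2\,\kappa .
\end{align*}
Here
$$G_a=\langle D\xi,\xi\rangle\langle D\eta,\eta\rangle-\langle D\xi,\eta\rangle^2\in[1,a^2].$$
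The numbers $C$ and $\kappa$ are bounded. They depend only on the point of $S$ and on the coordinates of $\xi$ and $\eta$ in the frame.

For $f=e^{2r}$, the tensor $q_r$ and its first two derivatives are $O(e^{-2r})$ in the orthonormal frame of $g_f$. So the curvatures of $g_f$ and of (\ref{asym}) differ by $O(e^{-2r})$. Letting $r\to\infty$ and using homogeneity, we obtain for all real $x,y$
$$-4(x^2+y^2)\le K(2,0,1;x,y)\le-(x^2+y^2).$$
Now
$$K(2,0,t;x,y)=K(2,0,1;x,ty)-(1-t^2)y^2G_2 .$$
Therefore $K(2,0,t;x,y)\in[-4,-1]$ when $0\le t\le1$ and $x^2+y^2=1$. Clearly $K(a,0,0;x,y)\in[-4,-1]$ as well when $1\le a\le2$. By continuity there are $\delta\in(0,1)$ and $r_0$ such that the curvatures of $g_f$ lie in $[-4-\varepsilon,-1+\varepsilon]$ wherever $r\ge r_0$, $|a'|\le\delta$, and
\begin{equation}\label{region}
|a-2|\le\delta\qquad\text{or}\qquad\bigl(t\le\delta\ \text{ and }\ 1\le a\le 2\bigr).
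\end{equation}
Enlarging $r_0$, we may also assume that cutting off $q_r$ in (\ref{asym}), over any unit interval beyond $r_0$, keeps the curvatures in this range.

{\sl The construction}. We keep the metric of $W$ for $r\le r_0$ and cut off $q_r$ on $[r_0,r_0+1]$. From there on we use $g_f$, starting with $f=e^{2r}$ and always keeping $|a'|\le\delta$. Note that $(\log t)'=a-2$. Decrease $a$ to $2-\delta$, hold it there until $t\le\delta$, and then decrease it to $1$. The metric is now $dr^2+e^{2r}h$ for a fixed metric $h$ on $S$.

Put $h_\tau=(1-\tau)h+\tau\varphi^*h$. For a function $\tau(r)$ with values in $[0,1]$ and $|\tau'|\le1$, the metric $dr^2+e^{2r}h_{\tau(r)}$ has curvatures
$$-1+O(|\tau'|+|\tau''|+e^{-r}),$$
with constants depending only on $h$ and $\varphi$. We let $\tau$ rise from $0$ to $1$, so far out and so slowly that this is within $\varepsilon$ of $-1$. Choose $b$ beyond the end of this interval. Near $r=b$ the metric is $dr^2+e^{2r}\varphi^*h$, and $\varphi$ glues it smoothly to $dr^2+e^{2r}h$ on $\{r\ge b\}$.

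Beyond $b$ we return to $g_f$. Increase $a$ from $1$ to $2$; meanwhile $t$ stays below $\delta$, and ends at some value $t_1$. Then let $a$ move in $[2,2+\delta]$ and come back to $2$, in such a way that $\int(a-2)\,dr=-\log t_1$. Now $f=e^{2r}$ again, and we restore $q_r$ over a unit interval. Condition (\ref{region}) holds wherever $g_f$ was used. The inequalities $e^r\le f\le e^{2r}$ hold because $a\ge1$ and $t\le1$.
\end{proof}

We recall some smoothing theory \cite{KS}. Let $V$ be a compact smooth manifold of dimension at least $6$. The concordance classes of smooth structures on $V$ which are standard near $\partial V$ form the group
$$\Sm(V)=[(V,\partial V),(\TO,*)],$$
the given structure being $0$. The space $\TO$ is an infinite loop space \cite{BV} with finite homotopy groups. We have $\pi_k(\TO)=\Theta_k$ for $k\ge5$, and the only non-zero homotopy group below degree $7$ is $\pi_3=\Z/2$. If $V$ is a submanifold of codimension zero in a closed manifold $M$, a class $\theta\in\Sm(V)$ extends by the standard structure to a class in $\Sm(M)$. We write $M_\theta$ for the resulting smooth manifold.

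\begin{lemma}\label{cover}
Let $M=\Gamma\backslash X$ be an $X$-manifold, $n\ge6$, and let $\varepsilon>0$. Suppose that the stabilizer $H$ of $P$ in $\Gamma$ is cocompact on $P$ and separable in $\Gamma$. Then there is a subgroup $\Gamma'\supset H$ of finite index with the following properties. The manifold $Y$ embeds in $M'=\Gamma'\backslash X$, and $M'_\theta$ has an $\varepsilon$-pinched metric for every $\theta\in\Sm(S\times[0,1])$, where $S\times[0,1]$ is a collar of the boundary of a tube around $Y$.
\end{lemma}

\begin{proof}
The smooth manifold $(S\times[0,1])_\theta$ is an $h$-cobordism, and its Whitehead torsion vanishes by topological invariance \cite{Cha}. By the $s$-cobordism theorem there is a diffeomorphism onto it from $S\times[0,1]$ which is the identity on $S\times\{0\}$. Let $\varphi_\theta$ be its restriction to $S\times\{1\}$. In any manifold containing the collar, changing the smooth structure by $\theta$ amounts to cutting along $S$ and regluing by $\varphi_\theta$.

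There are finitely many $\theta$. Apply Lemma \ref{metric} to each $\varphi_\theta$, with a small $\varepsilon'$ in place of $\varepsilon$, and let $R$ be the largest of the radii obtained. Since $H$ is cocompact on $P$, only finitely many double cosets $H\gamma H\ne H$ satisfy $d(P,\gamma P)\le2R+2$. By separability some subgroup $\Gamma'\supset H$ of finite index misses all of them. Then the tube $\{r\le R+1\}\subset W$ embeds isometrically in $M'$. Hence $M'_\theta$ has a metric with curvatures in $[-4-\varepsilon',-1+\varepsilon']$. After rescaling it is $\varepsilon$-pinched, if $\varepsilon'$ was small enough.
\end{proof}

The group $\Gamma$ is finitely generated and residually finite. So the trivial subgroup, the centralizer of an element, and the fixed subgroup of an automorphism are separable. In particular the lemma applies when $P$ is a point. It also applies when $P$ is the axis of an element $\gamma\neq1$, because the stabilizer of the axis is infinite cyclic and equals the centralizer of $\gamma$.

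\section{The six-dimensional case}

The groups $\Theta_5$ and $\Theta_6$ vanish, so for $\mathbb{CH}^3$ we must use $\pi_3(\TO)$, as Ontaneda did in constant curvature \cite{On}. For this we need a totally geodesic cycle which is non-zero modulo $2$. We detect it by its intersection with a complementary cycle, following the method of Millson and Raghunathan \cite{MR}.

\begin{lemma}\label{six}
There are a $\mathbb{CH}^3$-manifold $M=\Gamma\backslash X$ and a totally real, totally geodesic subspace $P\subset X$ of dimension $3$ with the following properties. The stabilizer $H$ of $P$ is cocompact on $P$ and separable in $\Gamma$, and the class of $Y=H\backslash P$ in $H_3(M,\F_2)$ is non-zero.
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/5}$, $\lambda=1-\zeta$ and $\omega=(1+\sqrt5)/2$. In $\Z[\zeta]$ we have $(\lambda^2)=(\sqrt5)$. On $\Z[\zeta]^4$, with basis $e_0,\dots,e_3$, consider the unimodular Hermitian form
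$$h(z)=-\omega|z_0|^2+|z_1|^2+|z_2|^2+|z_3|^2 .$$
Its Galois conjugate is positive definite, so its unitary group $U$ is a cocompact lattice in $U(3,1)$. Let $\Gamma$ be the subgroup of elements congruent to $1$ modulo $\sqrt5$. If $\mu$ is an eigenvalue of an element of finite order in $\Gamma$, then $(\mu-1)/\sqrt5$ is an algebraic integer all of whose conjugates have modulus less than $1$. So $\mu=1$. Hence $\Gamma$ is torsion-free and acts freely on $X$.

Complex conjugation $\sigma$ and the matrix $s=\operatorname{diag}(1,\zeta,\zeta^2,\zeta^3)\in U$ normalize $\Gamma$, so they act on $M$. Let $P$ be the fixed set of $\sigma$ in $X$. If $\gamma\in\Gamma$ and $\gamma P$ meets $P$, then $\gamma\sigma\gamma^{-1}\sigma\in\Gamma$ has a fixed point, so $\gamma$ is real. Thus $H$ is the fixed subgroup of $\sigma$ in $\Gamma$, which is separable, and $Y$ is a component of the fixed set of $\sigma$ in $M$. In particular $Y$ is compact. The fixed set $Y'$ of the antiholomorphic involution $s\sigma$ is also a closed $3$-dimensional submanifold of $M$. The two meet at the image of $[e_0]$. They are transverse there, since $s$ fixes no tangent vector at $[e_0]$ other than $0$. It suffices to show that they meet nowhere else.

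Suppose that the image of $z\in P$ lies in $Y'$. Then $z$ is fixed by $T=\gamma s$ for some $\gamma\in\Gamma$. The elements $T^5$ and $\bar TT$ belong to $\Gamma$ and fix $z$, so $T^5=1$ and $\bar T=T^{-1}$. Write $T=1+\lambda A$. Then $A$ is integral and
$$A\equiv-\operatorname{diag}(0,1,2,3)\pmod\lambda .$$
Since $(\zeta^j-1)/\lambda\equiv-j\pmod \lambda$, the eigenvalues of $T$ are $1,\zeta,\zeta^2,\zeta^3$. The differences $(\zeta^i-\zeta^j)/\lambda$ between the eigenvalues of $A$ are units. So the spectral projections of $T$ are integral, and congruent modulo $\lambda$ to the coordinate projections. They are real because $\bar T=T^{-1}$. Hence their entries lie in $\Z[\omega]$, and the congruences hold modulo $\sqrt5$.

The ring $\Z[\omega]$ is principal, so $\Z[\omega]^4$ has an orthogonal basis $u_0,\dots,u_3$ with $Tu_j=\zeta^ju_j$. Each $h(u_j)$ is a unit with positive conjugate. The units modulo squares are $\pm1,\pm\omega$, so after scaling $h(u_j)\in\{1,-\omega\}$. We have $u_j\equiv c_je_j\pmod{\sqrt5}$ with $c_j\in\F_5^\times$, and $-\omega\equiv2$ is not a square in $\F_5$. It follows that $h(u_j)=h(e_j)$ and $c_j=\pm1$. After changing signs, the matrix $g$ with $ge_j=u_j$ belongs to $\Gamma$. The only negative eigenline of $T$ is $[u_0]$. Hence $z=g[e_0]$, as required.
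\end{proof}

\section{Proof of Theorem \ref{main}}

Two more lemmas are required. The first is the argument of \cite{FJ89} which relates concordance to diffeomorphism.

\begin{lemma}\label{rigid}
Let $M$ be an $X$-manifold, $n\ge6$, and let $\theta,\theta'\in\Sm(M)$. If $M_\theta$ and $M_{\theta'}$ are diffeomorphic, then $\theta=f^*\theta'$ for an isometry $f$ of $M$. In particular, $M_\theta$ is an exotic smoothing whenever $\theta\neq0$.
\end{lemma}

\begin{proof}
A diffeomorphism $M_\theta\to M_{\theta'}$ is a homeomorphism $g$ of $M$. By Mostow rigidity it is homotopic to an isometry $f$. By the topological rigidity theorem of Farrell and Jones \cite{FJ93}, a homotopy equivalence of $M\times[0,1]$ which is a homeomorphism on the boundary is homotopic, relative to the boundary, to a homeomorphism. So $g$ and $f$ are topologically pseudo-isotopic, and the two pull-backs of the structure $\theta'$ are concordant.
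\end{proof}

Let $M$ be a closed connected oriented $n$-manifold and $\gamma\subset M$ an embedded loop. Collapsing the complement of a disc gives a map $c_0:M\to S^n$. Collapsing the complement of a tubular neighbourhood $S^1\times D^{n-1}$ of $\gamma$, and projecting, gives a map $c_1:M\to S^{n-1}$. It pulls a generator of $H^{n-1}(S^{n-1},\Z)$ back to the Poincar\'e dual of $\gamma$. We obtain homomorphisms
$$c_0^*:\Theta_n\to\Sm(M),\qquad c_1^*:\Theta_{n-1}\to\Sm(M).$$

\begin{lemma}\label{detect}
Assume that $n\ge8$.
\begin{enumerate}
\item If the Spivak fibration of $M$ is trivial, then $c_0^*$ is injective. If moreover $u(\gamma)=1$ for some $u\in H^1(M,\Z)$, then $c_1^*$ is injective.
\item Let $p$ be a prime with $2p-3\ge n$. If $u(\gamma)\ne0$ for some $u\in H^1(M,\F_p)$, then $c_1^*\Sigma\ne0$ for all $\Sigma\in\Theta_{n-1}\setminus p\,\Theta_{n-1}$.
\end{enumerate}
\end{lemma}

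\begin{proof}
Since $\TO$ is an infinite loop space, $\Sm(M)$ is a generalized cohomology group of $M$, and stable maps act on it.

(1) The Thom space of the normal bundle of $M$ is reducible \cite{At}. As the Spivak fibration is trivial, this gives a stable map $\mu:S^n\to M_+$ whose Hurewicz image is the fundamental class. Then $c_0\mu$ has degree $\pm1$, so $c_0^*$ is injective. The class $u$ is a map $M\to S^1$, hence a class in stable cohomotopy. Its cap product with $\mu$ is a stable map $\nu:S^{n-1}\to M_+$ with Hurewicz image $u\cap[M]$. The degree of $c_1\nu$ is $\pm u(\gamma)=\pm1$, so $c_1^*$ is injective.

(2) The stable stems have no $p$-torsion below degree $2p-3$. So the stable Hurewicz map of $M_+$ is a $p$-local isomorphism in degrees at most $n-1$. Let $Q=S^{n-2}\cup_pe^{n-1}$ be the Moore space. By the five lemma, every class in $H_{n-1}(M,\F_p)$ is the image of the top class of $Q$ under a stable map $\nu:Q\to M_+$. Choosing a suitable multiple of $u\cap[M]$, we arrange that $c_1\nu$ is the pinch map $Q\to S^{n-1}$; such maps are classified by $H^{n-1}(Q,\Z)=\Z/p$. The kernel of the map induced on $\pi_{n-1}(\TO)$ by the pinch map is $p\,\Theta_{n-1}$.
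\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{main}.}
By Lemmas \ref{cover} and \ref{rigid}, it is enough to find a submanifold $Y$ and a class $\theta\in\Sm(S\times[0,1])$ whose extension to the cover $M'$ of Lemma \ref{cover} is non-zero. If $Y$ is a point, we may put the disc defining $c_0$ inside the collar $S\times[0,1]$. If $Y$ is a closed geodesic, its normal bundle is trivial, and we may define $c_1$ by a parallel loop inside the collar. So the classes $c_0^*\Sigma$ and $c_1^*\Sigma$ are all of the required form.

{\sl Case $(2)$}. By Theorem \ref{spivak} and Lemma \ref{first}, $M_0$ has a finite cover $M=\Gamma\backslash X$ with trivial Spivak fibration and with an epimorphism $u:\Gamma\to\Z$. Choose $\gamma\in\Gamma$ with $u(\gamma)=1$. It is not a proper power, so it generates the stabilizer of its axis $P$. Apply Lemma \ref{cover} to $P$. The Spivak fibration of $M'$ is trivial, and the pull-back of $u$ takes the value $1$ on the geodesic $Y$. By Lemma \ref{detect}(1), every non-zero element of $\Theta_{2m-1}$ gives an $\varepsilon$-pinched exotic smoothing of $M'$.

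By \cite{WX}, which builds on \cite{KM,HHR}, the only odd-dimensional spheres with a unique smooth structure are $S^1$, $S^3$, $S^5$ and $S^{61}$. This settles all $m\ge4$ except $m=31$. In that case $\Theta_{62}\ne0$ \cite{BHHM}, and we take for $P$ a point and use $c_0^*$.

{\sl Case $(1)$}. Write $n=4j$, with $j\ge2$. The order of $\Theta_{n-1}$ is divisible by $2^{2j-1}-1$ \cite{KM}. By Zsigmondy's theorem \cite{Zs} there is a prime $p$ modulo which $2$ has order $2j-1$. Then $p$ divides $|\Theta_{n-1}|$, so we can choose $\Sigma\in\Theta_{n-1}\setminus p\,\Theta_{n-1}$. Moreover $p$ is odd and $p\equiv1\pmod{2j-1}$. Hence $p\ge n-1$ and $2p-3\ge n$.

We now reduce the holonomy to find a geodesic which is non-zero modulo $p$. Let $M_0=\Gamma_0\backslash X$ and $1\neq\gamma\in\Gamma_0$. By local rigidity \cite[Chapter VI]{Ra}, the adjoint representation embeds $\Gamma_0$, after conjugation, in $GL(k,\mathcal O[1/b])$. Here $\mathcal O$ is the ring of integers of a number field and $b$ is a positive integer. The matrix $\gamma$ has an eigenvalue $\rho$ of modulus greater than $1$, and we may assume that $\rho$ lies in the field. By Chevalley's theorem \cite[Th\'eor\`eme 1]{Che}, there is a positive integer $a$ prime to $b$ such that every element of $\langle\rho\rangle$ congruent to $1$ modulo $a$ is a $p$-th power in $\langle\rho\rangle$. If $\gamma^l\equiv1\pmod a$, then $(\rho^l-1)/a$ is integral over $\mathcal O[1/b]$, so $p$ divides $l$. Thus the reduction of $\gamma$ modulo $a$ generates a finite cyclic group of order divisible by $p$.

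Let $\Gamma\subset\Gamma_0$ be the preimage of this cyclic group. There is a homomorphism $u:\Gamma\to\F_p$ with $u(\gamma)\ne0$. It is also non-zero on a generator of the stabilizer in $\Gamma$ of the axis $P$ of $\gamma$. Apply Lemma \ref{cover} to $\Gamma$ and $P$. The pull-back of $u$ to $M'$ is non-zero on $Y$, and Lemma \ref{detect}(2) gives $c_1^*\Sigma\ne0$.

{\sl The case $X=\mathbb{CH}^3$}. This is the only space with $n\ge 6$ not yet treated. Take $M$ and $Y$ from Lemma \ref{six}. The complex structure identifies the normal bundle of $Y$ with its tangent bundle, which has a nowhere zero section because $Y$ has odd dimension. So $Y$ can be pushed into the interior of the collar $S\times[0,1]$. For a compact $6$-manifold $V$ we have $\Sm(V)=H^3(V,\partial V;\F_2)$. Let $\theta$ be the class dual to the pushed copy of $Y$. Its extension to the cover $M'$ of Lemma \ref{cover} is dual to $[Y]\in H_3(M',\F_2)$. This class is non-zero, because its image in $H_3(M,\F_2)$ is non-zero.
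\hfill$\square$

\section{Proof of Corollary \ref{sums}}

By Theorem \ref{spivak}, $M_0$ has a finite cover with trivial Spivak fibration. Apply Lemma \ref{cover} to this cover, with $P$ a point, and call the resulting manifold $M$. The connected sum $M\#\Sigma$ is the smoothing given by $c_0^*\Sigma$, so it has an $\varepsilon$-pinched metric.

Suppose that $M\#\Sigma$ and $M\#\Sigma'$ are diffeomorphic. By Lemma \ref{rigid}, $c_0^*\Sigma=f^*c_0^*\Sigma'$ for an isometry $f$ of $M$. The map $c_0f:M\to S^n$ has degree $\pm1$, so $f^*c_0^*\Sigma'=c_0^*(\pm\Sigma')$. The Spivak fibration of $M$ is trivial, so $c_0^*$ is injective by Lemma \ref{detect}(1). Hence $\Sigma=\pm\Sigma'$.
\hfill$\square$

\end{document}
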